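\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}[1]{\mathbb{E}\left(#1\right)}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\capa}{cap}

\title{Transience of finite horizon Lorentz gases\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite horizon Lorentz gas with bounded geometry in $\R^d$, $d\ge3$, is transient. The scatterers are arbitrary uniformly convex bodies. Their arrangement need not be periodic or random, and nothing is assumed about the complexity of the singularities. The result follows from an inequality, valid in all dimensions and for overlapping scatterers, which bounds the flux of trajectories escaping from a region from below by the capacity of that region in an electrical network.

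\medskip\noindent{\bf MSC2020:} 37C83, 37A40, 60J45, 82C40.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Lorentz gas consists of a point particle which moves at unit speed in $\R^d$ and reflects elastically off fixed convex scatterers. It has finite horizon if the time between collisions is bounded, and it is transient if almost every trajectory goes to infinity.

By analogy with P\'olya's theorem one expects transience whenever $d\ge3$, however the scatterers are arranged. The difficulty is that for a general arrangement there is no compact quotient to work on and no randomness to average over.

In Part \ref{fluxpart} we prove an inequality of the form
\[\flux(A,Z)\ge c\,\capa(A^\circ,Z^\circ).\]
The left hand side is the measure of the trajectories which leave a set of scatterers $A$ and do not come back before hitting a set $Z$, which may be empty. The right hand side is the corresponding capacity in any network drawn among the scatterers (Theorem \ref{fluxtheorem}).

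We deduce that a billiard table containing a transient network is transient (Theorem \ref{transiencetheorem}). In particular this settles the question above for all finite horizon Lorentz gases with bounded geometry (Corollary \ref{polya}).

The remaining parts supply the tools. In Part \ref{exchangepart} we study the operation of exchanging the futures of two trajectories. In Part \ref{zeroonepart} we prove a zero-one law for invariant sets compatible with this operation (Theorem \ref{zeroone}). In Part \ref{poincarepart} we use compactness to turn the zero-one law into a Poincar\'e inequality with a uniform constant (Proposition \ref{poincare}).

Most earlier work concerns periodic arrangements. In the plane these satisfy a central limit theorem \cite{bunimovich-sinai} and are recurrent \cite{conze,schmidt}, and local perturbations were treated in \cite{dsv}. Statistical properties in higher dimension were studied by Chernov \cite{chernov}. B\'alint and T\'oth proved exponential mixing under a hypothesis on the complexity of the singularities \cite{balint-toth}, and later showed that this complexity can grow exponentially \cite{balint-toth2}. See also the recent preprint \cite{dimthree} on dimension three.

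For aperiodic arrangements, Lenci related recurrence to ergodicity in the plane and proved that recurrence is topologically typical there \cite{lenci,lenci2}. Random Lorentz tubes are recurrent \cite{seri}, and Lutsko and T\'oth obtained diffusion in a low density limit \cite{lutsko-toth}. We refer to \cite{demers-liverani,szasz} for surveys. We have found no transience theorem for arbitrary arrangements in the literature. Our method gives only a lower bound for the flux, so it proves neither recurrence nor a central limit theorem.

\part{Escaping flux and transience\label{fluxpart}}

The capacity of a Markov chain is at least that of its symmetrization (see \cite{gaudilliere-landim}). The aim of this part is to obtain a similar statement for billiards. The randomness comes from revealing the scatterers hit by the particle one at a time, as in Gordin's martingale method \cite{gordin}. For geodesic flows on abelian covers an analogue of P\'olya's theorem is due to Rees \cite{rees}.

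\section{Preliminaries}

\subsection{Tables}

Fix $d\ge2$ and $K\ge2$. Consider a family $(B_a)$ of compact convex bodies in $\R^d$ with $C^2$ boundary, called scatterers, and let $Q$ be the complement of their union.

A collision is \emph{regular} if it is not tangential and occurs at a point belonging to only one scatterer. A flight is regular if it meets the scatterers only at its endpoints, and both of these are regular collisions. A piece of trajectory is regular if all its flights are.

We call the family a \emph{table} if it has bounded geometry and finite horizon in the following sense.
\begin{enumerate}
\item[(T1)] The principal curvatures of each scatterer lie in $[1/K,K]$, and its shape operator is $K$-Lipschitz.
\item[(T2)] Each open unit ball meets at most $K$ scatterers. At boundary points of two different scatterers which are less than $1/K$ apart, the outer normals form an angle in $[1/K,\pi-1/K]$.
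\item[(T3)] Each segment of length $K$ contains the center of a ball of radius $1/K$ which lies in a scatterer.
\item[(T4)] A regular trajectory has at most $K$ collisions in an open time interval of length one.
\end{enumerate}

For the usual Lorentz gas, whose scatterers are uniformly separated, (T2) and (T4) hold automatically once $K$ is large. For overlapping scatterers, bounds such as (T4) are proved in \cite{bfk} under a non-degeneracy condition.

Unless otherwise stated $c$ and $C$ denote positive constants depending only on $d$ and $K$.

\subsection{The collision map}

Let $M_a$ be the set of regular collisions with $B_a$, and $M$ the union of the $M_a$. A collision is described by the outer normal $\mathbf n$ at the point of impact $q$, and the outgoing velocity $v$. Thus $M_a$ is an open subset of $S^{d-1}\times S^{d-1}$.

The collision map $T$ preserves the measure $d\mu=(v\cdot\mathbf n)\,dq\,dv$. A point of $M$ is regular if its whole trajectory is, and almost every point is regular.

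Given such a point $x$, let $a_i,q_i,v_i,t_i$ be the scatterer, position, outgoing velocity and time of its $i$-th collision. Flight $i$ goes from $q_i$ to $q_{i+1}$ and has length $\ell_i$. We set $\kappa_i=|v_i-v_{i-1}|=2v_i\cdot\mathbf n_i$.

We call $(a_i)_{i\in\Z}$ the \emph{word} of $x$, and $(a_i)_{i\le0}$ and $(a_i)_{i\ge0}$ its \emph{past} and \emph{future}. Let $\G_n=\sigma(a_i:i\le n)$. Conditional expectations are taken with respect to $\mu$, which is $\sigma$-finite on each $\G_n$.

Two regular points $x,y\in M_a$ are \emph{exchangeable} if there is a regular point $[x,y]$ with the past of $x$ and the future of $y$, and also a regular point $[y,x]$ with the past of $y$ and the future of $x$.

\subsection{Networks}

A \emph{network} in a table is a connected simple graph whose vertices form a $1/K$-separated subset of $Q$, such that adjacent vertices are joined by a path of length at most $K$ staying at distance at least $1/K$ from the scatterers.

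For sets of vertices $U,V$ let $\capa(U,V)$ be the infimum of $\sum_{o\sim o'}(m(o)-m(o'))^2$ over square summable functions $m$ equal to $1$ on $U$ and to $0$ on $V$. Since degrees are bounded, the network is transient if and only if $\capa(\{o\},\emptyset)>0$ (see \cite[Chapter 2]{lyons-peres}).

If $A$ is a set of scatterers, $M_A$ denotes the union of the $M_a$ with $a\in A$. We let $A^\circ$ be the set of vertices $o$ such that every scatterer within distance $K+1$ of $o$ belongs to $A$.

For a vertex $o$, let $\nu_o$ be the law of the first collision of a particle started at a uniform point of the ball of radius $1/(2K)$ around $o$, in a uniform direction. One has $\nu_o\le C\mu$, and by (T3) this collision occurs within distance $K+1$ of $o$.

\section{The flux inequality}

For disjoint sets of scatterers $A$ and $Z$, with $A$ finite, let $\flux(A,Z)$ be the measure of the set of $x\in M_A$ which do not return to $M_A$ before visiting $M_Z$. This includes the points which never return.

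\begin{theorem}[Flux inequality]\label{fluxtheorem}
There is $c=c(d,K)>0$ such that for every table, every network in it, and all $A,Z$ as above,
\[\flux(A,Z)\ge c\,\capa(A^\circ,Z^\circ).\]
\end{theorem}

We give the proof now, relying on the following result from Part \ref{poincarepart}.

\begin{proposition}[Local Poincar\'e inequality]\label{poincare}
Let $F$ be a bounded Borel function of the future. Set $f=\E{F|\G_0}$ and $\Delta_n=\E{F|\G_n}-\E{F|\G_{n-1}}$, and let $m(o)$ be a median of $f$ under $\nu_o$. Then for adjacent vertices of any network one has $(m(o)-m(o'))^2\le C\mathcal E(o)$, where
\[\mathcal E(o)=\int_M\Big(|f\circ T-f|^2+\sum_{n\ge1}n^{-2}\Delta_n^2\Big)(1+|q_0-o|)^{-d-1}\,d\mu.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{fluxtheorem}]
Fix $0<s<1$ and let $\tau$ be the first $n\ge0$ with $a_n\in A\cup Z$. Define $F=s^\tau$ if $\tau<\infty$ and $a_\tau\in A$, and $F=0$ otherwise. The set where $F=s^n$ has measure at most $\mu(M_A)$, so $F$ and $f$ are in $L^2(\mu)$.

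One has $f=1$ on $M_A$, $f=0$ on $M_Z$, and $f=s\,\E{f\circ T|\G_0}$ elsewhere. By invariance of $\mu$ it follows that
\begin{equation}\label{energy}
\tfrac12\|f\circ T-f\|_2^2=\int f\,\big(f-\E{f\circ T|\G_0}\big)\,d\mu\le\int_{M_A}(1-F\circ T)\,d\mu.
\end{equation}
The right hand side converges to $\flux(A,Z)$ when $s\to1$.

On $\{\tau<n\}$ one has $\Delta_n=0$, while on $\{\tau\ge n\}$
\[\Delta_n=s^n\big(f\circ T^n-\E{f\circ T^n|\G_{n-1}}\big).\]
Since $f\circ T^{n-1}$ is $\G_{n-1}$-measurable, $\|\Delta_n\|_2\le\|f\circ T-f\|_2$. As the vertices are separated, this gives $\sum_o\mathcal E(o)\le C\|f\circ T-f\|_2^2$.

The function $m$ equals $1$ on $A^\circ$ and $0$ on $Z^\circ$. It is square summable because $m(o)^2\le2\int f^2d\nu_o$ and $\sum_o\nu_o\le C\mu$. Proposition \ref{poincare} therefore yields $\capa(A^\circ,Z^\circ)\le C\|f\circ T-f\|_2^2$, and we conclude by \eqref{energy}.
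\end{proof}

\section{Applications}

\begin{theorem}[Transience]\label{transiencetheorem}
Suppose that a table contains a transient network and that $Q$ has only one unbounded component. Then almost every trajectory in this component goes to infinity, in both time directions.
\end{theorem}
\begin{proof}
Let $E^+$ and $E^-$ be the sets of regular points whose future, respectively past, contains each letter finitely many times. Up to null sets both coincide with the dissipative part in the Hopf decomposition of $T$ (see \cite[Section 1.1]{aaronson}).

Choose a finite $A$ with $A^\circ\ne\emptyset$. By Theorem \ref{fluxtheorem} the points of $M_A$ which never return form a wandering set of positive measure. Hence $\mu(E^+)>0$, and all points of $E^+$ lie in the unbounded component.

If $x,y$ are exchangeable, then $x\in E^-$ if and only if $[x,y]\in E^-$, and $y\in E^+$ if and only if $[x,y]\in E^+$. We will show in Corollary \ref{nonsingular} that $[x,y]$ avoids any given null set for almost all exchangeable pairs. So $\one_{E^+}(x)=\one_{E^+}(y)$ for almost all of them, and the result follows from the zero-one law (Theorem \ref{zeroone}).
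\end{proof}

\begin{corollary}[P\'olya's theorem for Lorentz gases]\label{polya}
Let $d\ge3$, and consider any uniformly separated family of scatterers in $\R^d$ satisfying (T1) and (T3). Then almost every trajectory goes to infinity. Moreover, if $A_R$ is the set of scatterers meeting a ball of radius $R$, then $\flux(A_R,\emptyset)\ge cR^{d-2}$ for all large $R$, where $c$ depends also on the separation.
\end{corollary}
\begin{proof}
For a small $r>0$ the closed $r$-neighborhoods of the scatterers are uniformly separated convex bodies of bounded diameter. Take the grid $L\Z^d$ with $L$ large. Move each vertex lying in one of these bodies to its boundary, and replace each piece of an edge inside a body by a shortest path along its boundary.

After increasing $K$ this is a network isomorphic to $\Z^d$. In $\Z^d$ a ball of radius $R$ has capacity of order $R^{d-2}$. Since $Q$ is connected, Theorems \ref{fluxtheorem} and \ref{transiencetheorem} apply.
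\end{proof}

The same network shows that in the plane the flux from a large fixed set to distance $R$ is at least $c/\log R$.

\part{Exchanging futures\label{exchangepart}}

In this part we construct many exchangeable pairs and show that the exchange has a regular Jacobian. This is a version of Sinai's absolute continuity theorem \cite{sinai}. To obtain constants which are stable when the table changes, we work with words instead of invariant manifolds. As in \cite{bfk}, we exploit the fact that a trajectory is the shortest path visiting its scatterers in the given order.

\section{Generalized orbits}

\subsection{A monotone quantity}

A \emph{generalized orbit} for a finite or infinite word $(a_i)$ consists of points $q_i'\in B_{a_i}$ and vectors $|v_i'|\le1$ with the following properties. First, $q_{i+1}'-q_i'=\ell_i'v_i'$ where $\ell_i'=|q_{i+1}'-q_i'|$. Second, at each interior index $v_i'-v_{i-1}'$ lies in the outer normal cone of $B_{a_i}$ at $q_i'$.

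These are the optimality conditions for minimizing the convex function $\sum|q_{i+1}'-q_i'|$. Hence generalized orbits exist for every finite word and choice of endpoints, and by compactness for every infinite word.

Let $x$ be a regular piece of trajectory and $z$ a generalized orbit with the same word on $[m,n]$. Set $u_i=q_i'-q_i$ and $w_i=v_i'-v_i$. To each end $k\in\{i,i+1\}$ of flight $i$ we attach the numbers
\[P=w_i\cdot u_k,\qquad Y=|u_k|^2-(u_k\cdot v_i)^2.\]
Notice that $\sqrt Y$ is the distance from $q_k'$ to the line containing flight $i$ of $x$.

\begin{lemma}[Growth]\label{growth}
The quantity $P$ increases by at least $\ell_i|w_i|^2/2$ along flight $i$, and by at least $\kappa_i|u_i|^2/(2K)$ across collision $i$.

Furthermore, there is $\theta=\theta(K)\in(0,1)$ such that if $P\ge0$ at an end with index $k$, then $Y\le C\theta^{n-k}|u_n|^2$ there, and $P$ obeys the same bound provided $n-k>K$. If $P\le0$, the same holds for $Y$ and $|P|$ with $k-m$ and $u_m$ in place of $n-k$ and $u_n$.
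\end{lemma}
\begin{proof}
Choose numbers $s_i$ with $s_{i+1}-s_i=\ell_i'-\ell_i$. At the end $k$ of flight $i$ set
\[\alpha=u_k\cdot v_i'-s_k,\qquad\beta=s_k-u_k\cdot v_i,\qquad I_k=|u_k|^2-s_k^2,\]
so that $P=\alpha+\beta$.

Let $\gamma_i=1-v_i\cdot v_i'\ge|w_i|^2/2$. Along flight $i$, the numbers $\alpha$ and $\beta$ increase by $\ell_i\gamma_i$ and $\ell_i'\gamma_i$ respectively, and
\[I_{i+1}-I_i=2\ell_i'\alpha+2\ell_i\beta+2\ell_i\ell_i'\gamma_i,\]
where $\alpha,\beta$ are taken at the start of the flight.

Across collision $i$, the number $\alpha$ does not decrease, by convexity. The number $\beta$ increases by $-\kappa_iu_i\cdot\mathbf n_i\ge\kappa_i|u_i|^2/(2K)$, because $B_{a_i}$ lies in a ball of radius $K$ tangent to it at $q_i$. This proves the first claim.

Suppose that $\alpha,\beta,I\ge0$ at some end. From then on all three are non-decreasing. Interpolating $I$ linearly in the time of $x$, its slope on flight $i$ is at least twice the value of $\beta$ at the start of that flight. Also, $\beta$ jumps by at least $\kappa_iI_i/(2K)$ at collision $i$.

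In any time interval of length $K$ one has $\sum\kappa_i\ge K^{-2}$. Otherwise $x$ would stay at distance less than $1/K$ from a straight segment, contradicting (T3). Hence $I$ is multiplied by at least $1+K^{-2}$ in each interval of length $2K$. By (T4) it grows exponentially in the number of collisions.

If $P\ge0$, choose $s_k$ so that $\beta=0$. Then $\alpha=P$ and $I_k=Y$, and the bound on $Y$ follows from $I_n\le|u_n|^2$. Choosing instead $\alpha=0$ gives $\beta=P$ and $I_k\ge0$, so $I\ge2P$ one unit of time later. This bounds $P$. The case $P\le0$ follows by reversing time.
\end{proof}

The constant $\theta$ is fixed from now on. Since $u$ and $w$ are bounded, at both ends of flight $i$ one has
\begin{equation}\label{twosided}
|P|+Y\le C\theta^{\min(i-m,\,n-i)}.
\end{equation}
Also, $P\le0$ throughout if $n=+\infty$, and $P\ge0$ throughout if $m=-\infty$. In particular a regular point is determined by its word, so $[x,y]$ is well defined.

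\subsection{Margins}

Let $h_i$ be the smaller of $1$ and the distance from $q_i$ to the scatterers other than $B_{a_i}$. Let $b_i$ be the distance from flight $i$ to the scatterers other than $B_{a_i}$ and $B_{a_{i+1}}$. The \emph{margin} of flight $i$ is
\[\sigma_i=\min(\kappa_ih_i,\ \kappa_{i+1}h_{i+1},\ b_i).\]
Observe that $\ell_{i-1},\ell_i\ge h_i$.

\begin{lemma}[Stability]\label{stability}
Suppose that $|P|,Y\le\eta^2$ at both ends of flights $i-1$, $i$ and $i+1$, where $\eta\le c\sigma_i(x)$. Then flight $i$ of $z$ is regular, and $u_i,u_{i+1},w_{i-1},w_i,w_{i+1}$ have norm at most $C\eta/\sigma_i(x)$. If $\eta\le c\sigma_i(x)^2$, then also $\sigma_i(z)\ge\sigma_i(x)/4$.
\end{lemma}
\begin{proof}
For $k\in\{i,i+1\}$ the increments of $P$ give
\[|u_k|\le C\eta/\kappa_k\le h_k/10,\qquad|w_{k-1}|,|w_k|\le2\eta/h_k\le\kappa_k/10.\]
So $q_k'$ belongs to no other scatterer, and the two adjacent flights of $z$ have positive length and unit velocities. These velocities differ, hence $q_k'$ is on the boundary and the collision is a non-tangential specular reflection.

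Flight $i$ of $z$ stays within $\eta$ of the line through $q_i$ and $q_{i+1}$. Thus each of its points is within $\eta<b_i$ of flight $i$ of $x$, or within $|u_k|+\eta<h_k$ of an endpoint $q_k$. It therefore meets no third scatterer. The last claim follows from the bounds on $u$ and $w$.
\end{proof}

\begin{lemma}[Small margins are rare]\label{rare}
For every $a$, $i\in\Z$ and $\delta>0$,
\[\mu\{x\in M_a:\sigma_i(x)\le\delta\}\le C\delta(1+|i|)^d.\]
\end{lemma}
\begin{proof}
At most $C(1+|i|)^d$ scatterers can be reached in $|i|$ flights, so by invariance it suffices to treat $i=0$.

By the transversality in (T2), the part of $\partial B_a$ where $0<h_0\le r$ has area at most $Cr$. Since $\mu$ has density $\kappa_0/2$, this gives $\mu\{\kappa_0h_0\le\delta\}\le C\delta$ in $M_a$. The same follows for $\kappa_1h_1$ by invariance.

If $b_0\le\delta<1$, then either $h_0$ or $h_1$ is at most $\delta$, or the line of the flight misses one of boundedly many scatterers by at most $\delta$. On $M_a$ the measure $\mu$ is the invariant measure on outgoing lines, and such lines have measure at most $C\delta$.
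\end{proof}

\subsection{Jacobi fields}

Tangent vectors to $M$ correspond to Jacobi fields $(\xi,\dot\xi)$ orthogonal to the velocity. These are affine along flights. At collision $i$ they become $(R_i\xi,\ R_i\dot\xi+\Theta_iR_i\xi)$, where $R_i$ is the reflection. The operator $\Theta_i$ is $\kappa_i$ times the second fundamental form, pulled back to $v_i^\perp$ by projection along $v_i$ (see \cite{bcst}). So $\kappa_i/K\le\Theta_i\le4K/\kappa_i$.

The linearization of $P$ is the quadratic form $\xi\cdot\dot\xi$. It is non-decreasing and jumps by at least $\kappa_i|\xi|^2/K$. As in Lemma \ref{growth}, $|\xi|^2$ grows at least like $c\theta^{-n}$ over the following $n$ collisions once $\xi\cdot\dot\xi\ge0$. The same holds backwards in time once $\xi\cdot\dot\xi\le0$.

Consider fields with $\dot\xi=U_i\xi$ just after collision $i$, where $U_i$ is symmetric and non-negative. We extend operators by zero in the direction of the velocity. Then
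\begin{equation}\label{riccati}
U_{i+1}=R_{i+1}U_i(1+\ell_iU_i)^{-1}R_{i+1}+\Theta_{i+1},
\end{equation}
and flight $i$ expands transversal volume by $e^{\lambda_i}$, where $\lambda_i=\log\det(1+\ell_iU_i)$. A \emph{point source} at index $j$ is the solution with $U_j=+\infty$ on $v_j^\perp$.

\begin{lemma}[Distortion]\label{distortion}
Let $j<i$. Suppose that two pieces of trajectory have the same word on $[j,i+1]$, margins at least $\sigma$ there, and corresponding collisions within $\eta$ of each other. Then for any non-negative solutions of \eqref{riccati} along them,
\[|\lambda_i-\lambda_i'|\le C\sigma^{-2}\big((i-j)\eta+\theta^{i-j}\big).\]
The last term may be omitted if both are point sources at $j$.
\end{lemma}
\begin{proof}
The right hand side of \eqref{riccati} has norm at most $C/\sigma$. By (T1) it is Lipschitz with constant $C\sigma^{-2}$ in the two collisions involved. It is $1$-Lipschitz in $U_i$, because
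\[U(1+\ell U)^{-1}-U'(1+\ell U')^{-1}=(1+\ell U)^{-1}(U-U')(1+\ell U')^{-1}.\]
This accounts for the term $(i-j)\eta$.

For two solutions along the same trajectory, iterate the last identity. The initial difference gets multiplied on each side by the inverse, or inverse transpose, of a map $\xi_{j+1}\mapsto\xi_i$. These inverses have norm at most $C\theta^{(i-j)/2}$, which gives the other term.
\end{proof}

\section{The exchange map}

\subsection{Rectangles}

Tables $\T_k$ \emph{converge} to a table $\T$ if each scatterer of $\T$ is the $C^2$ limit of scatterers of $\T_k$ with the same label, and the remaining scatterers leave every compact set. By the Arzel\`a--Ascoli theorem every sequence of tables has a convergent subsequence, after relabeling. We compare phase spaces using the coordinates $(\mathbf n,v)$. A finite regular piece of trajectory of $\T$ persists in $\T_k$ for large $k$, and its margins converge.

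Fix such a sequence, possibly constant, and set $p=d+6$. A future is \emph{$n_0$-good} if, for every power of two $n\ge n_0$, some regular piece of trajectory with word $a_0,\ldots,a_{4n}$ has all margins larger than $n^{-p}$. Good pasts are defined by reversing time. These notions depend on the table.

Let $G(n_0)$ be the set of regular points satisfying $\sigma_i>n^{-p}$ for all such $n$ and all $-4n\le i<4n$. These points have good past and future. By Lemma \ref{rare}, in every table
\begin{equation}\label{tail}
\mu(M_a\setminus G(n_0))\le Cn_0^{-5}.
\end{equation}

\begin{lemma}[Rectangles]\label{rectangles}
Let $x_0$ be a regular point of $\T$ and fix $n_0$. For every sufficiently large $N$ the following holds in $\T$, and in $\T_k$ for large $k$.

Each word which agrees with that of $x_0$ on $[-N,N]$ and has $n_0$-good past and future is the word of a regular point. This point satisfies $\sigma_i\ge c'(1+|i|)^{-p}$ for all $i$, where $c'>0$ depends neither on the word nor on $k$.
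\end{lemma}
\begin{proof}
Take a generalized orbit $z$ for the word. For a power of two $n\ge n_0$, compare $z$ with the piece of trajectory in the definition of a good future. By \eqref{twosided} and Lemma \ref{stability}, once $n$ is large all flights $i\in[n,2n]$ of $z$ are regular with margin at least $n^{-p}/4$. The past is handled in the same way.

There remain the flights with $|i|\le n_1$, where $n_1$ does not depend on $N$. For these we compare $z$ on $[-N,N]$ with the trajectory of $x_0$, or with its continuation in $\T_k$. Its margins for $|i|\le n_1$ are bounded below independently of $N$, so Lemma \ref{stability} applies when $N$ is large.
\end{proof}

We denote by $R(x_0)$ the set of regular points given by the lemma, in the table under consideration.

\subsection{The Jacobian}

Let $x_0,y_0\in M_a$ be exchangeable in $\T$. Fix $n_0$, and an $N$ for which Lemma \ref{rectangles} applies to the four points $x_0,y_0,[x_0,y_0],[y_0,x_0]$. Then $\Phi(x,y)=([x,y],[y,x])$ is an involution of
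\[\Psi=\big(R(x_0)\times R(y_0)\big)\cup\big(R([x_0,y_0])\times R([y_0,x_0])\big).\]
Write $\mu^2=\mu\otimes\mu$ on $M_a\times M_a$.

\begin{proposition}[An invariant density for the exchange]\label{exchange}
In $\T$, and in $\T_k$ for large $k$, there is a function $\psi$ vanishing off $\Psi$ such that $\psi\mu^2$ is $\Phi$-invariant. It satisfies $1/C'\le\psi\le C'$ on $\Psi$, and
\[\sum_{n\ge1}n^2\|\psi_n-\psi_{n-1}\|_2^2\le C',\qquad\text{where }\psi_n=\E{\psi|\G_n\otimes\G_n}.\]
The constant $C'$ does not depend on $k$.
\end{proposition}
\begin{proof}
All estimates below are uniform on $\Psi$ and in $k$. Margins decay at most polynomially, so their effect is absorbed by exponentially small terms.

For $(x,y)\in\Psi$ let $z=[x,y]$ and $z'=[y,x]$. By Lemma \ref{distortion}, the values $\lambda_i(x)$ computed from a point source at $j$ converge when $j\to-\infty$. Using these limits define
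\[\log J(x,y)=\sum_{i\in\Z}\big(\lambda_i(x)+\lambda_i(y)-\lambda_i(z)-\lambda_i(z')\big).\]

For large $i>0$, by \eqref{twosided} and Lemma \ref{stability}, the orbits of $z$ and $y$ are exponentially close on $[i/2,i+1]$, and so are those of $z'$ and $x$. For $i<0$ we pair $z$ with $x$ and $z'$ with $y$ on $[2i,i+1]$. By Lemma \ref{distortion} the $i$-th term is exponentially small in $|i|$. Hence $\log J$ is bounded, and clearly $J\circ\Phi=1/J$.

If two pairs in $\Psi$ have the same words on $[-n,n]$, their terms with $|i|\le n/4$ are exponentially close in $n$, by the same argument. Therefore so are their values of $J$.

We now show that $J$ is the Jacobian of $\Phi$. Among the points with a given word on $[-n,n]$, the endpoints $(q_{-n},q_n)$ determine the point, since $P$ vanishes identically when they agree. Computing the expansion of a point source at $-n$ one obtains $d\mu=W_n\,dq_{-n}\,dq_n$, where
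\[W_n=\tfrac14\kappa_{-n}\kappa_n\,\ell_{-n}^{\,1-d}\exp\Big(-\sum_{|i|<n}\lambda_i\Big)\]
and the $\lambda_i$ are those of this point source.

Let $z_n$ be a generalized orbit with the word of $z$ on $[-n,n]$ and endpoints $q_{-n}(x)$ and $q_n(y)$. These are exponentially close in $n$ to the corresponding points of $z$. By monotonicity $|P|$ is then exponentially small on the whole interval, and so are all the $u_i$ and $w_i$. For large $n$ it follows, as in Lemma \ref{stability}, that $z_n$ is a regular piece of trajectory. Its collision of index $0$ converges to $z$. Define $z_n'$ symmetrically.

The map $(x,y)\mapsto(z_n,z_n')$ permutes pairs of words and permutes endpoint coordinates. It therefore sends $J_n\mu^2|_\Psi$ to a measure bounded by $\mu^2$, where
\[J_n=\frac{W_n(z_n)W_n(z_n')}{W_n(x)W_n(y)}.\]

In $J_n$ the ratio of the boundary factors tends to $1$. The terms of the sum converge individually to those of $\log J$. They are exponentially small in $|i|$ uniformly in $n$, by Lemma \ref{distortion}, where for $i\le-n/2$ we use its last assertion. Hence $J_n\to J$.

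Fatou's lemma applied to non-negative continuous test functions gives $\Phi_*(J\mu^2|_\Psi)\le\mu^2|_\Psi$. Setting $\psi=\sqrt J\,\one_\Psi$, this says that $\Phi_*(\psi\mu^2)\le\psi\mu^2$. The two measures have the same mass, so they are equal.

Finally let $n\ge N$. Enlarge $\Psi$ by dropping those conditions on the futures which involve letters beyond $n$. The resulting set is $\G_n\otimes\G_n$-measurable, and by \eqref{tail} its measure exceeds that of $\Psi$ by at most $C'n^{-5}$. Together with the continuity of $J$ proved above this gives $\|\psi-\psi_n\|_2^2\le C'n^{-5}$, which completes the proof.
\end{proof}

By \eqref{tail}, countably many sets $\Psi$ cover almost all exchangeable pairs. This has the following consequence.

\begin{corollary}[Non-singularity]\label{nonsingular}
If $\mu(X)=0$, then $[x,y]\notin X$ for almost every exchangeable pair.
\end{corollary}

\part{A zero-one law\label{zeroonepart}}

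The result of this part is a local ergodic theorem in the tradition of Sinai and Chernov \cite{sinai-chernov} (see also \cite{liverani-wojtkowski,bcst}). Estimate \eqref{tailbound} below plays the role of their tail bound. We use it to show that an invariant set has finite perimeter, and then study a single blow-up of its boundary. This avoids any hypothesis on how the singularities intersect.

\section{Invariant sets compatible with exchange}

\begin{theorem}[Zero-one law]\label{zeroone}
Let $E\subset M$ be $T$-invariant up to a null set, and suppose that $\one_E(x)=\one_E(y)$ for almost every exchangeable pair. Then $\one_E$ is almost everywhere constant on the collisions of each component of $Q$.
\end{theorem}

\subsection{Exchanging nearby points}

Fix $a$. Let $N^+(r)$ be the set of points of $M_a$ which are not regular or satisfy $\sigma_i<r\theta^{|i|/2}$ for some $i\ge0$. Define $N^-(r)$ in the same way with $i<0$. By Lemma \ref{rare},
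\begin{equation}\label{linear}
\mu(N^\pm(r))\le Cr.
\end{equation}

Let $\Sigma\subset M_a$ be a compact set of points all of whose past flights are regular. Any finite number of past margins is bounded below near $\Sigma$. So only a tail of the sum leading to \eqref{linear} contributes, and for each fixed $j$
\begin{equation}\label{tailbound}
\mu\{x\in N^-(j\delta):\operatorname{dist}(x,\Sigma)\le3\delta\}=o(\delta)\quad\text{when }\delta\to0.
\end{equation}

\begin{lemma}[Nearby points]\label{nearby}
For each compact $L\subset M_a$ there is a constant $C_L$ with the following property. Let $x,y\in L$ be regular and sufficiently close, and let $z$ be a generalized orbit with the past of $x$ and the future of $y$.

Then collision $0$ of $z$ is regular, and the corresponding point of $M_a$ satisfies $|z-x|+|z-y|\le C_L|x-y|$. The future flights of $z$ are regular if $y\notin N^+(C_L|z-y|)$, and its past flights are regular if $x\notin N^-(C_L|z-x|)$.
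\end{lemma}
\begin{proof}
In this proof constants depend on $L$, on which $\kappa_0$ and $h_0$ are bounded below.

Let $u,w$ be the differences between $z$ and $y$ in position and incoming velocity at collision $0$. Let $\tilde u,\tilde w$ be those between $z$ and $x$.

For the pair $(y,z)$ one has $P\le0$ on flight $0$, so the jump at collision $0$ gives $-w\cdot u\ge c|u|^2$. For the pair $(x,z)$ one has $P\ge0$ at the start of flight $-1$, so $\tilde w\cdot\tilde u\ge c|\tilde w|^2$. Adding these,
\[c(|u|^2+|\tilde w|^2)\le\tilde w\cdot(\tilde u-u)+(\tilde w-w)\cdot u\le C|x-y|(|u|+|\tilde w|).\]
Thus $|u|+|\tilde w|\le C|x-y|$. Also $\ell_0|w_0|^2/2\le-w_0\cdot u$ for the pair $(y,z)$, whence $|w_0|\le C|u|$. This proves the first claim.

It also shows that $|P|\le C|u|^2$ on all future flights. By Lemma \ref{growth} one obtains $|P|+Y\le C\theta^i|u|^2$ on flight $i\ge0$. Now apply Lemma \ref{stability}. For $i=0$ its proof uses flight $-1$ only to control collision $0$, which we have already done. The past is symmetric.
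\end{proof}

\subsection{Singular contacts}

A ray in $Q$ fails to end in a regular collision only if its first contact with the scatterers is a tangency, or lies in an edge $\partial B_b\cap\partial B_{b'}$. We call this a \emph{singular contact}.

The lines tangent to $B_b$ form a $C^1$ hypersurface in the space of lines, whose tangent space is given by $\xi\cdot\mathbf n=0$ at the contact. Edges are submanifolds of codimension two by (T2), so the lines which cross an edge without being tangent to it form an immersed hypersurface. A line tangent to an edge is tangent to a scatterer.

We record the conclusion. There is a countable family of $C^1$ hypersurfaces such that each line with a singular contact lies on one of them, whose tangent space at that line contains all Jacobi fields with $\xi=0$ at the contact.

\subsection{Proof of Theorem \ref{zeroone}}

We work in local coordinates on $M_a$, and set $D=2d-2$. By Lemma \ref{nearby} and \eqref{linear}, for each compact $L$ and small $\delta$,
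\[\iint_{x,y\in L,\ |x-y|<\delta}|\one_E(x)-\one_E(y)|\,dx\,dy\le C_L\delta^{D+1}.\]
Hence the mollifications of $\one_E$ have gradients bounded in $L^1_{\mathrm{loc}}$, and $E$ has locally finite perimeter in $M$.

We claim that the perimeter vanishes. If not, De Giorgi's structure theorem \cite[Theorem 3.59]{afp} gives a compact subset $\Sigma$ of a $C^1$ hypersurface, with $\mathcal H^{D-1}(\Sigma)>0$, such that at each $x\in\Sigma$ the rescalings of $E$ converge in measure to a half-space bounded by the tangent hyperplane $H_x$.

Call a subspace of $T_xM$ \emph{dispersing} if it is a graph over the coordinate $\xi$, and $\xi\cdot\dot\xi\ge0$ on it just before the collision. Such a subspace has dimension $d-1$. Because of the jump at the collision, it meets the closed cone
\[\mathcal C_x=\{\xi\cdot\dot\xi\le0\text{ just after the collision}\}\]
only at $0$.

We will show that $H_x$ contains a dispersing subspace for almost every $x\in\Sigma$. Reversing time, it then also contains a subspace of $\mathcal C_x$ of dimension $d-1$. The two subspaces span $T_xM$, which is a contradiction.

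Suppose first that the backward trajectory of $x$ has a singular contact. The fields vanishing at the first such contact form a dispersing subspace. It is tangent to a hypersurface through $x$ belonging to a fixed countable family. Two $C^1$ hypersurfaces have the same tangent space at $\mathcal H^{D-1}$-almost every common point, which settles this case.

Passing to compact subsets, we may now assume that all past flights are regular on $\Sigma$. Let $V_x$ be the space of Jacobi fields for which $\xi$ is bounded in the past. By exponential growth these are exactly the fields with $\xi\cdot\dot\xi\ge0$ at all negative times. For such a field $|\xi|$ is non-decreasing, so the field is determined by $\xi$ at time $0$. Also, $V_x$ contains any limit of point sources receding into the past. Therefore $V_x$ is dispersing.

Let $\omega(x,j,\delta)$ be $\delta^{-D}$ times the measure of $N^+(\delta/j)\cup N^-(j\delta)$ in the ball of radius $3\delta$ around $x$. By Fubini's theorem, \eqref{linear} and \eqref{tailbound},
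\[\limsup_{\delta\to0}\int_\Sigma\omega(x,j,\delta)\,d\mathcal H^{D-1}(x)\le C_\Sigma/j.\]
Applying Fatou's lemma twice, for almost every $x\in\Sigma$
\begin{equation}\label{density}
\liminf_{j\to\infty}\liminf_{\delta\to0}\omega(x,j,\delta)=0.
\end{equation}

Fix such an $x$, and suppose that some unit vector $e\in V_x$ is not in $H_x$. Fix $r>0$ much smaller than the distance from $e$ to $H_x$, and let $0<\rho<r$. Choose $x'$ uniformly in the ball of radius $r\delta$ around $x-\delta e$, and then $y'$ uniformly in the ball of radius $\rho\delta$ around $x'+2\delta e$.

With probability tending to one, exactly one of $x',y'$ belongs to $E$. Both points have densities $O(\delta^{-D})$, uniformly in $\rho$. So by \eqref{density} we may fix a large $j$ and a sequence $\delta\to0$, independent of $\rho$, along which both points avoid $N^+(\delta/j)\cup N^-(j\delta)$ with probability at least $1/2$.

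We show that such pairs are exchangeable when $\rho$, and then $\delta$, are small. Let $z$ be a generalized orbit with the past of $x'$ and the future of $y'$. By Lemma \ref{nearby}, $|z-x'|=O(\delta)$, and the past flights of $z$ are regular because $j$ is large.

The inequality $P\ge0$ holds on every past flight for the pair $(x',z)$. Each $T^{-n}$ is $C^1$ near $x$, so dividing by $\delta^2$ shows that every limit point of $(z-x')/\delta$ lies in $V_x$. Likewise, $P\le0$ on flight $0$ for $(y',z)$ shows that every limit point of $(z-y')/\delta$ lies in $\mathcal C_x$.

The latter limit points are within $\rho$ of $V_x$, since $e\in V_x$. As $V_x\cap\mathcal C_x=\{0\}$, it follows that $|z-y'|\le C_x\rho\delta$ for small $\delta$. For small $\rho$ this is less than $\delta/(jC_L)$, and the future flights of $z$ are regular by Lemma \ref{nearby}. The same argument applies with $x'$ and $y'$ interchanged.

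We have found a set of exchangeable pairs of positive measure on which $\one_E$ takes different values. This is impossible, so $V_x\subset H_x$ and the claim is proved.

Thus $\one_E$ agrees almost everywhere with a locally constant function on $M$. Assign to $(q,v)\in Q\times S^{d-1}$ the value of this function at the next collision, or at the previous one, whenever one of them is regular. By invariance the two definitions are compatible, and they give a locally constant function.

It is undefined only on the closed set where both contacts are singular. The Jacobi fields along a line which vanish at one or the other of two distinct points span all Jacobi fields. So this set lies in countably many transversal intersections of two hypersurfaces. It therefore cannot disconnect $Q_0\times S^{d-1}$, for any component $Q_0$ of $Q$. This proves the theorem.\qed

\part{The local Poincar\'e inequality\label{poincarepart}}

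It remains to prove Proposition \ref{poincare}. The zero-one law is qualitative. We make it quantitative by truncating $f$ between two medians and passing to a limit table.

\section{Proof of Proposition \ref{poincare}}

Suppose that the proposition fails. Then there are tables $\T_k$, adjacent vertices $o_k,o_k'$, and functions $F_k$ for which $\mathcal E_k(o_k)/(m_k(o_k)-m_k(o_k'))^2\to0$.

Translating the table and applying an affine map to $F_k$, we may assume that
\[o_k=0,\qquad m_k(o_k)=0,\qquad m_k(o_k')=1,\qquad\mathcal E_k(0)\to0.\]
Along a subsequence $\T_k\to\T$ and $o_k'\to o'$. The paths joining $0$ to $o_k'$ show that $0$ and $o'$ lie in the same component $Q_0$ of the limit table.

Let $g_k=\min(1,\max(0,f_k))$, which is a function of the past. We will show that a subsequence converges to a constant on the collisions of $Q_0$.

\subsection{Exchangeable points have close values}

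Let $x_0,y_0\in M_a$ be exchangeable in $\T$, fix $n_0$, and let $\psi$ be the density given by Proposition \ref{exchange} in $\T_k$. We drop the index $k$ for a moment, and set $\phi(x,y)=g(x)-g(y)$.

The exchange preserves pasts and swaps futures. So it preserves $\phi$ and changes the sign of $F(x)-F(y)$. Since $\psi\mu^2$ is invariant,
\[\int\psi\phi\,\big(F(x)-F(y)\big)\,d\mu^2=0.\]

Now $\phi^2\le\phi\,(f(x)-f(y))$, and $F=f+\sum_n\Delta_n$ in $L^2(M_a)$. The functions $\Delta_n(x)-\Delta_n(y)$ are martingale differences for the filtration $\G_n\otimes\G_n$, while $\phi$ is measurable at time $0$ and $|\phi|\le1$. Hence
\begin{align*}
\int\psi\phi^2\,d\mu^2&\le-\sum_{n\ge1}\int(\psi_n-\psi_{n-1})\,\phi\,\big(\Delta_n(x)-\Delta_n(y)\big)\,d\mu^2\\
&\le C\Big(\sum_{n\ge1}n^2\|\psi_n-\psi_{n-1}\|_2^2\Big)^{1/2}\Big(\sum_{n\ge1}n^{-2}\int_{M_a}\Delta_n^2\,d\mu\Big)^{1/2}.
\end{align*}
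By Proposition \ref{exchange} this is at most a constant independent of $k$ times $\mathcal E_k(0)^{1/2}$. It therefore tends to $0$.

In the limit table let $X(x_0)$ be the set of points of $G(n_0)$ whose word agrees with that of $x_0$ on $[-N,N]$. Any finite number of the conditions defining this set persists in $\T_k$ for large $k$, and the remaining ones are controlled uniformly by \eqref{tail}. So the part of $X(x_0)$ lying outside the rectangle $R(x_0)$ of $\T_k$ has measure tending to $0$. The same holds for $y_0$.

Since $\psi\ge1/C'$ on the product of the rectangles, one obtains
\begin{equation}\label{close}
\int_{X(x_0)\times X(y_0)}|g_k(x)-g_k(y)|^2\,d\mu^2\to0.
\end{equation}
Here $g_k$ is extended by zero outside the phase space of $\T_k$.

\subsection{Passing to the limit}

Every regular point is exchangeable with itself, and countably many sets $X(x_0)$ cover almost all of $M$. By \eqref{close} with $y_0=x_0$, the function $g_k$ is asymptotically constant on each of them. Hence a subsequence converges locally in measure to a function $g$.

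By \eqref{close} again, $g(x)=g(y)$ for almost every exchangeable pair.

The maps $T_k$ converge to $T$ almost everywhere, and preserve measures with densities uniformly comparable to that of $\mu$. Approximating $g$ by continuous functions one obtains $g_k\circ T_k\to g\circ T$ locally in measure. Since $|g_k\circ T_k-g_k|\le|f_k\circ T_k-f_k|$ and $\mathcal E_k(0)\to0$, the function $g$ is $T$-invariant.

Theorem \ref{zeroone}, applied to the sets $\{g>t\}$, shows that $g$ equals a constant $g_0$ almost everywhere on the collisions of $Q_0$.

The first collision maps defining $\nu_{o_k}$ and $\nu_{o_k'}$ also converge almost everywhere, and these measures have bounded densities. So for each $\epsilon>0$ both measures give vanishing mass, in the limit, to the set $\{|g_k-g_0|>\epsilon\}$.

But by the choice of medians, $g_k=0$ with $\nu_{o_k}$-probability at least $1/2$, and $g_k=1$ with $\nu_{o_k'}$-probability at least $1/2$. Hence $g_0$ equals both $0$ and $1$. This contradiction proves the proposition.\qed

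\end{document}
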